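\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathcal K}\newcommand{\U}{\mathcal U}\newcommand{\V}{\mathcal V}
\newcommand{\D}{\mathcal D}\newcommand{\M}{\mathcal M}\newcommand{\A}{\mathcal A}
\newcommand{\MF}{\mathrm{MF}}\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\Osc}{Osc}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\artanh}{artanh}

\begin{document}
\title[Landau theory with long-range interactions]{Landau theory, critical points and tricritical points\\ in spin systems with long-range interactions}
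\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study spin systems on $\Z^d$, $d\ge1$, with an arbitrary compact spin space and couplings proportional to $|x-x'|_1^{-s}$. Biskup, Chayes and Crawford showed that the first-order transitions of mean-field theory persist when $s$ is close to $d$. We prove that its critical and tricritical points persist too, with their classical exponents. The main theorem applies near any parameter point where the mean-field free energy has a unique minimizer with at most one soft direction. There the true free energy is the minimum of a smooth Landau function. This is exact where the Landau function is convex along its soft direction, and elsewhere the error is an arbitrarily high power of the non-convexity. No symmetry of the spins and no correlation inequality is assumed. As applications we obtain the terminal critical point of the $q$-state Potts model in a positive field for every $q\ge3$, and the tricritical points of the three-state Potts model in a negative field and of the Blume--Capel model.
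\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Mean-field theory predicts lines of first-order transitions, and it predicts how they end. A line may stop at a critical point, where the jump closes like a square root. It may also turn into a line of continuous transitions at a tricritical point.

The first kind of prediction is well understood. Biskup and Chayes~\cite{BC} confirmed it in high dimensions, and Biskup, Chayes and Crawford~\cite{BCC} confirmed it for spread-out reflection positive couplings. Contour methods do the same for particular Kac models~\cite{LMP,GM}. These arguments do not reach the second kind. They compare the system with mean-field theory up to a small but fixed error, while the wells of the free energy become arbitrarily shallow near a critical point. This limitation is stressed in~\cite{BCC}. That paper describes the terminal point and the tricritical point of the mean-field Potts model in a field, and it suggests that a variety of mean-field critical behaviors should occur in actual lattice systems.

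Classical exponents are known for Ising-type ferromagnets, including long-range ones~\cite{AF,HHS}. The lace expansion and random walk methods control the high-temperature side of some other models~\cite{BHH,DMPS}. These results use symmetry and correlation inequalities. The renormalization group has been applied to hierarchical models~\cite{BS}, to the high-temperature side of long-range $|\varphi|^4$ models~\cite{Sl}, and to the tricritical two-point function of a weakly coupled $|\varphi|^6$ model~\cite{BLS}. The transition line of the nearest-neighbor Blume--Capel model has both continuous and discontinuous parts~\cite{GKP}, but the exponents at their junction are not obtained there. We know of no earlier proof, for a translation-invariant pair interaction on $\Z^d$, of the tricritical magnetization exponents, or of the critical exponents at the terminal point of the Potts model.

\subsection{Models of interest}
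The spins $S_x$ lie in a compact set $\Omega\subset\R^N$. Their \emph{a priori} law $\mu_0$ is a probability measure whose support affinely spans $\R^N$. We also fix a finite vector $\psi$ of bounded Borel functions on $\Omega$. The parameters are $\theta=(\beta,h,\vartheta)$, and the Boltzmann weight is
\begin{equation}\label{model}
\exp\Big\{\frac\beta2\sum_{x,x'}J(x-x')\,S_x\cdot S_{x'}+\sum_x\big(h\cdot S_x+\vartheta\cdot\psi(S_x)\big)\Big\}.
\end{equation}
The couplings are the power laws of~\cite{BCC}, with $s=d+\alpha$:
\[
J(0)=0,\qquad J(x)=c_\alpha|x|^{-d-\alpha}\quad(x\ne0),\qquad \sum_xJ(x)=1 .
\]
Lattice distances are always $\ell^1$ distances. Throughout, $\alpha>0$ is small but fixed.

Let $F(\theta)=-\lim|\Lambda|^{-1}\log Z_\Lambda$ be the free energy. The set $\M(\theta)$ of \emph{extremal magnetizations} consists of all limits of $-\nabla_hF(\theta_n)$, where $\theta_n\to\theta$ and $F$ is differentiable in $h$ at $\theta_n$. It is nonempty and has a closed graph. It is a single point exactly when $F$ is differentiable in $h$ at $\theta$. Otherwise there are translation-invariant Gibbs states with different magnetizations.

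\subsection{Outline of results}
The mean-field bound of~\cite{BCC} says that physical magnetizations minimize the mean-field free energy up to a fixed error. We replace that free energy by a nearby smooth function, for which the error \emph{vanishes to arbitrarily high order at the critical point}. The analysis of a critical or tricritical point then becomes a Taylor expansion.

The proof introduces the interaction one scale at a time and treats the rest as a mean field, as in~\cite{LP,BS,Hu}. Two obstacles arise. First, the Gaussian fields usually used for this are unbounded, and a large field can drive the system into another phase. We use bounded fields, confined to a convex region that the mean-field map sends into itself. The price is a set of extra spin interactions, each either tiny or rarely felt, and all of them can be handled at the initial scale. Second, the susceptibility must be bounded sharply in inhomogeneous fields. We show that crude bounds on higher derivatives imply a local Landau equation, and that this equation implies the sharp bound. The sharp bound in turn carries the crude bounds to the next scale.

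Several tools are borrowed. They are the loss networks of Fern\'andez, Ferrari and Garcia~\cite{FFG}, the use of Langevin dynamics to bound correlations~\cite{NS}, Polchinski's equation~\cite{BBD}, and the combination of Jensen's inequality with the infrared bound from~\cite{BC,BCC}.

\subsection{Organization}
Sect.~\ref{s2} sets up the mean-field theory, and Sect.~\ref{s3} states the results. Sect.~\ref{s4} proves the general theorem. Sect.~\ref{s5} contains the mean-field computations, and Sect.~\ref{s6} derives the critical behavior of the actual systems.

\section{Mean-field theory}\label{s2}

\subsection{Soft directions}
The mean-field free-energy function is
\[
\Phi^\MF(\theta,m)=\sup_{b\in\R^N}\Big\{b\cdot m-\log\int e^{(b+h)\cdot S+\vartheta\cdot\psi(S)}\mu_0(\dd S)\Big\}-\frac\beta2|m|^2 .
\]
It is analytic in the interior of the convex hull of the support of $\mu_0$, and its minimizers lie in that interior.

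\begin{definition}
A point $\theta_0=(\beta_0,h_0,\vartheta_0)$ with $\beta_0>0$ is \emph{simple} if $\Phi^\MF(\theta_0,\cdot)$ has a unique global minimizer $m_0$, and its Hessian at $m_0$ has a kernel of dimension at most one.
\end{definition}

At a simple point we use orthogonal coordinates $m-m_0=(u,z)\in\R\times\R^{N-1}$, with $u$ along an eigenvector for the lowest eigenvalue. Let $B=\{|u|\le u_0,\ |z|\le u_0\}$ with $u_0$ small. Suppose that $\theta$ is near $\theta_0$ and that $\Phi$ is $C^3$-close to $\Phi^\MF$. Then $\Phi$ is uniformly convex in $z$ on $B$, and its minimizers in $z$ form a curve $z=\zeta(\theta,u)$, the \emph{valley}. We define the \emph{reduced function} and the \emph{non-convexity} of $\Phi$ by
\[
f(\theta,u)=\min_z\Phi(\theta,u,z),\qquad \kappa(\theta)=\max_{|u|\le u_0}\big(-f''(\theta,u)\big)_+ .
\]
Primes denote derivatives in $u$. On the valley, $f''$ is a Schur complement of the Hessian. The distance to the valley is at most $C|\partial_z\Phi|$. Hence
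\begin{equation}\label{hess}
\nabla_m^2\Phi(\theta,m)\ge-\kappa(\theta)-C|\partial_z\Phi(\theta,m)|,\qquad m\in B .
\end{equation}
The function $f^\MF(\theta_0,\cdot)$ is analytic with a strict minimum at $0$. So for small $u_0$, both $u\,(f^\MF)'$ and $(f^\MF)''$ are positive on $0<|u|\le2u_0$.

A \emph{reflection} at $\theta_0$ is an orthogonal involution $O$ of $\R^N$ that preserves $\mu_0$ and $\psi$, fixes $h_0$, and reverses $u$.

\begin{definition}
Let $\mathcal P$ be a two-dimensional affine family of parameters through a simple point $\theta_0$, and write $f=f^\MF$. All derivatives below are evaluated at $(\theta_0,0)$.
\begin{enumerate}
\item $\theta_0$ is a \emph{mean-field critical point} of $\mathcal P$ if $f''=0<f^{(4)}$ and the map $\theta\mapsto(f',f'')$ has an invertible differential on $\mathcal P$.
\item $\theta_0$ is a \emph{mean-field tricritical point} of $\mathcal P$ if some reflection fixes the field $h$ throughout $\mathcal P$, if $f''=f^{(4)}=0<f^{(6)}$, and if $\theta\mapsto(f'',f^{(4)})$ has an invertible differential on $\mathcal P$.
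\end{enumerate}
\end{definition}

\subsection{The Potts and Blume--Capel models}
The $q$-state Potts model has coupling $\beta J(x-x')$ between equal spins and a field $h$ acting on state $1$. It has the form~\eqref{model}, with spins at the vertices of a regular simplex. In terms of the fractions $x_k$ of the states,
\[
\Phi^\MF=\sum_{k=1}^q\Big(x_k\log x_k-\frac\beta2x_k^2\Big)-hx_1
\]
up to a function of $\theta$. The Blume--Capel model has $S\in\{-1,0,1\}$ and $\psi(S)=S^2$. We replace $\vartheta$ by the single-site probability $p$ that $S\ne0$.

\begin{proposition}\label{MF}
\begin{enumerate}
\item For $q\ge3$, the Potts model has a mean-field critical point at $\beta=4(q-1)/q$, $h=\log(q-1)-2(q-2)/q$.
\item For $q=3$, it has a mean-field tricritical point at $\beta=18/7$, $h=3/7-\log(7/4)$.
\item The zero-field Blume--Capel model has a mean-field tricritical point at $\beta=3$, $p=1/3$.
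\end{enumerate}
\end{proposition}

The existence of these points is classical; see~\cite{SF,BEG,BCC}. We check the hypotheses of our definitions in Sect.~\ref{s5}.

\section{Main results}\label{s3}

\subsection{General theory}

\begin{theorem}[Landau theory]\label{main}
Let $d\ge1$, let $\theta_0$ be simple, let $u_0$ be small enough, and let $M\ge10$. There is a ball $\U$ around $\theta_0$ with the following property. For each $\epsilon>0$ and all sufficiently small $\alpha$, there is a function $\Phi$ on $\U\times B$ with $\|\Phi-\Phi^\MF\|_{C^M}\le\epsilon$ such that, for all $\theta\in\U$,
\begin{equation}\label{mainF}
\Big|F(\theta)-\min_B\Phi(\theta,\cdot)\Big|\le\epsilon\,\kappa(\theta)^M .
\end{equation}
Moreover $\M(\theta)\subset B$, and
\begin{equation}\label{mainm}
\Phi(\theta,m)\le\min_B\Phi(\theta,\cdot)+\epsilon\,\kappa(\theta)^M\qquad\text{for all }m\in\M(\theta).
\end{equation}
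Here $\kappa$ is the non-convexity of $\Phi$. Given a reflection $O$ at $\theta_0$, one can take $\Phi$ invariant under $(h,m)\mapsto(Oh,Om)$.
\end{theorem}

In particular, Landau theory is exact wherever $\kappa=0$. No assumption is made on the order of the degeneracy at $\theta_0$, or on the other local minima of $\Phi^\MF$.

\subsection{Critical and tricritical points}
In the next two theorems, $u$ denotes the soft coordinate of an extremal magnetization. The coordinates in the statements tend to their mean-field counterparts as $\alpha\downarrow0$. All asymptotic relations hold at \emph{fixed} $\alpha$.

\begin{theorem}[Critical points]\label{crit}
Let $\theta_0$ be a mean-field critical point of $\mathcal P$, and let $\alpha$ be small. There are $C^2$ coordinates $(a_1,a_2)$ on $\mathcal P$ near $\theta_0$, a $C^2$ function $u_\theta$ and a constant $a_4>0$ such that the following hold near $a_1=a_2=0$, with $w=u-u_\theta$.
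\begin{enumerate}
\item If $a_2\ge0$, then $\M(\theta)$ is a single point.
\item If $a_1=0<a_2$, then $\partial w/\partial a_1=1/a_2$. If $a_2=0$, then $w\sim(a_1/a_4)^{1/3}$ as $a_1\to0$.
\item For each small $a_2<0$ there is phase coexistence at some $a_1=o(|a_2|^{3/2})$. The coexisting phases include two with $w\sim\pm(|a_2|/a_4)^{1/2}$ as $a_2\uparrow0$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Tricritical points]\label{tri}
Let $\theta_0$ be a mean-field tricritical point of $\mathcal P$, and let $\alpha$ be small. There are $C^2$ coordinates $(a_2,a_4)$ on $\mathcal P$ near $\theta_0$ and constants $a_6,A>0$ such that the following hold near $a_2=a_4=0$.
\begin{enumerate}
\item If $a_4\ge0$, there is a continuous transition at $a_2=0$. For $a_2\ge0$, $\M(\theta)$ is a single point with $u=0$. As $a_2\uparrow0$, every extremal magnetization satisfies
\[
|u|\sim(|a_2|/a_4)^{1/2}\quad\text{if }a_4>0,\qquad |u|\sim(|a_2|/a_6)^{1/4}\quad\text{if }a_4=0 .
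\]
\item For each small $a_4<0$ there is a first-order transition at some $a_2\sim3a_4^2/(16a_6)$. There a phase with $u^2=o(|a_4|)$ coexists with two phases with $u^2\sim3|a_4|/(4a_6)$.
\item At $a_2=a_4=0$, an additional field $h'\downarrow0$ in the $u$-direction produces $u\sim(Ah'/a_6)^{1/5}$.
\end{enumerate}
\end{theorem}

\subsection{Results for the Potts and Blume--Capel models}
Combining these theorems with Proposition~\ref{MF} gives the following.

\begin{corollary}
Fix $d\ge1$ and $q\ge3$, and let $s>d$ be close enough to $d$.
\begin{enumerate}
\item In the $q$-state Potts model, first-order transitions in positive field terminate at a critical point. Its exponents are $1/2$ for the jump, $1$ for the susceptibility, and $\delta=3$.
\item The three-state Potts model in negative field and the zero-field Blume--Capel model each have a tricritical point, where first-order transitions meet a line of continuous ones. The magnetization exponent is $1/2$ on the line. At the tricritical point it is $1/4$, and $\delta=5$.
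\end{enumerate}
As $s\downarrow d$, these points converge to those of Proposition~\ref{MF}.
\end{corollary}

\subsection{Discussion}
Theorem~\ref{main} applies equally to higher multicritical points with one soft direction. When $N=1$, it applies at every point with a unique mean-field minimizer.

The results have three limitations. We need $\alpha$ small, whereas classical exponents are expected for all $\alpha<\min(d/2,2)$; finite-range models are not treated. Points with several minimizers or several soft directions are not covered. Finally, where $\kappa>0$ the theorem is not exact, so it does not exclude further jumps of a size bounded by a high power of $\kappa$.

\section{Proofs: General theory}\label{s4}

Constants $C,c>0$ may depend on $d$, the single-spin data, $\theta_0$, $u_0$ and $M$. They never depend on $\alpha$, the volume or the scale. We assume throughout that $\alpha$ is small and that $\theta$ is close to $\theta_0$. Put $R=2M+4$ and $\gamma=1/32$.

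Let $\bar m=\sqrt{\beta_0}\,m_0$ and $\sigma_x=\sqrt\beta S_x-\bar m$. The weight~\eqref{model} becomes $e^{(\sigma,J\sigma)/2}\prod_x\mu_\theta(\dd S_x)$, where
\[
\mu_\theta=e^{h\cdot S+\vartheta\cdot\psi+\bar m\cdot\sigma+|\bar m|^2/2}\mu_0 .
\]
Let $G(b)=\log\int e^{b\cdot\sigma}\dd\mu_\theta$, and let $G^*$ be its Legendre transform. In the new variable, $\Phi^\MF$ is $\Phi_0(m)=G^*(m)-|m|^2/2$, and its minimizer at $\theta_0$ is $0$. This change of variable only multiplies $\kappa$ by $1/\beta$. From now on magnetizations refer to $\sigma$.

\subsection{A trapping region}
For a compact convex set $\K$, let $\K_r$ be its closed $r$-neighborhood and $s_\K$ its support function. Recall that
\begin{equation}\label{dual}
\tfrac12\dist(m,\K)^2=\max_k\{k\cdot m-s_\K(k)-\tfrac12|k|^2\}.
\end{equation}

\begin{lemma}\label{trap}
For every small $\rho>0$ there are $\eta>0$ and a compact convex set $\K$, with $0$ in its interior and $\K_{4\eta}\subset\{|m|\le2\rho\}$, such that for all $\theta$ near $\theta_0$,
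\begin{equation}\label{trapeq}
G(b+k)-G(b)\le s_\K(k)+\tfrac12|k|^2,\qquad b\in\K_{4\eta},\ k\in\R^N .
\end{equation}
In particular $\nabla G(\K_{4\eta})\subset\K$.
\end{lemma}

\begin{proof}
First take $\theta=\theta_0$. Let $\ell$ be the affine function with $\ell(\pm\rho)=\zeta(\pm\rho)$. Consider the double cone $\mathcal C=\{|u|+|z-\ell(u)|\le\rho\}$, whose two tips lie on the valley. We claim that for $b\in\mathcal C$, every minimizer of
\[
Q(m)=G^*(m)-b\cdot m-\tfrac12\dist(m,\mathcal C)^2
\]
lies in the interior of $\mathcal C$.

Since $Q=\Phi_0+O(\rho)$, a minimizer $m=(u,z)$ has $|m|\le\delta$, where $\delta\ge\rho$ tends to $0$ with $\rho$. It satisfies $\nabla\Phi_0(m)=b-\pi$, where $\pi=(u_\pi,z_\pi)$ is the projection of $m$ on $\mathcal C$. Let $H>0$ be the $z$-Hessian at $0$, and put $\xi=z-\zeta(u)$. Then
\[
\partial_z\Phi_0=H\xi+O(\delta|\xi|),\qquad \partial_u\Phi_0=f'(u)+O(\delta|\xi|).
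\]
Also $\ell'=O(\rho)$ and $|\zeta(u)-\ell(u)|\le C\delta\,\big||u|-\rho\big|$. Suppose that $m$ is not in the interior of $\mathcal C$.

If $\pi$ is a tip, say $u_\pi=\rho$, then $u\ge\rho$ and $b-\pi=(-e,O(e))$ for some $e\ge0$. Hence $\xi=O(e)$, and $-e=\partial_u\Phi_0\ge f'(u)-C\delta e$. This is impossible because $f'(u)>0$.

Otherwise $z_\pi-\ell(u_\pi)=e\nu$ with $e=\rho-|u_\pi|>0$ and $|\nu|=1$. Then $m=\pi+r\mathbf n$ with $r\ge0$ and an outer normal $\mathbf n=(\tau-\ell'\cdot\nu,\nu)$. Here $\tau=\operatorname{sign}u_\pi$, or $\tau\in[-1,1]$ if $u_\pi=0$. In either case $u$ and the first component of $\mathbf n$ have a nonnegative product, and $\xi=(e+r)(\nu+O(\delta))$. Therefore $\mathbf n\cdot\nabla\Phi_0(m)\ge c(e+r)>0$. This contradicts $\mathbf n\cdot(b-\pi)\le0$, and the claim follows.

So $\nabla G(b)$ is interior to $\mathcal C$, it is the only minimizer of $Q$, and $\min Q=-G(b)$. By~\eqref{dual}, for $k\ne0$,
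\[
G(b+k)-s_{\mathcal C}(k)-\tfrac12|k|^2\le-Q(\nabla G(b+k))<G(b).
\]
The gap divided by $|k|$ has positive limits as $k\to0$ and diverges as $k\to\infty$. By compactness, the gap is at least $c(\rho)|k|$ for all $b\in\mathcal C$. Half of this margin survives a small change of $\theta$. Take for $\K$ a slightly shrunken copy of $\mathcal C$, and choose $\eta$ with $\K_{4\eta}\subset\mathcal C$.
\end{proof}

The radius $\rho$ will enter~\eqref{hess} through terms $C\rho t$ with $C$ independent of $\rho$. We fix $\rho$ so small that these are less than $t/10$. Other constants may now depend on $\K$ and $\eta$.

\subsection{Decomposition of the couplings}
A \emph{box} $Q$ is a product of integer intervals, and $\langle Q\rangle$ denotes the sum of their cardinalities. We use the identities
\[
|x|^{-s}=\frac1{\Gamma(s)}\int_0^\infty v^{s-1}e^{-v|x|}\dd v,\qquad
e^{-v|n|}=4\sinh^2(v/2)\sum_{L\ge1}(L-|n|)_+e^{-vL}.
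\]
They give $J(x-x')=\sum_{Q\ni x,x'}\varpi(\langle Q\rangle)$ for $x\ne x'$, where
\[
\varpi(\ell)=\frac{c_\alpha}{\Gamma(s)}\int_0^\infty v^{s-1}e^{-v\ell}\big(2\sinh(v/2)\big)^{2d}\dd v\asymp\alpha\,\ell^{-3d-\alpha},\qquad\ell>d .
\]
For $i\ge i_0:=\lceil1/\alpha\rceil$, put
\[
Y_i=\sum_{i^8\le\langle Q\rangle<(i+1)^8}\varpi(\langle Q\rangle)\,1_Q\otimes1_Q,\qquad T_i=\sum_{i'\ge i}Y_{i'},\qquad J_i=J-T_i .
\]
The kernels $Y_i$ are translation invariant, nonnegative and positive semidefinite. Let $w_i$ and $t_i$ be the row sums of $Y_i$ and $T_i$. Summing over shapes of boxes gives
\[
w_i\asymp\alpha i^{-1-8\alpha},\qquad t_i\asymp i^{-8\alpha},\qquad Y_i(0)\le Cw_ii^{-8d}.
\]
Let $\|E\|_*=\sup_x\sum_{x'}|E(x,x')|(1+|x-x'|)^\gamma$. Then $\|J_{i_0}\|_*\le C\alpha^{3/4}$ and $1-C\alpha^{3/4}\le t_{i_0}\le1$.

Partition $\Z^d$ into cubic \emph{cells} of side $\ell_*=\lfloor\sqrt{i_0}\rfloor$. For a box $Q$ write $p_Q=1_Q/|Q|$.

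\begin{lemma}\label{sparse}
For each $i\ge i_0$ there is a periodic family $\mathcal O_i$ of boxes $Q_o$, with strengths $n_o\ge i$, such that the following hold with $p_o=p_{Q_o}$. Each $Q_o$ is a union of cells, with $|Q_o|\ge i^6$ and $\diam Q_o\le Ci^8$. The function $\sum_on_op_o$ is a constant, at most $w_i$. The kernel $\bar Y_i=\sum_on_op_o\otimes p_o$ satisfies $\|Y_i-\bar Y_i\|_*\le Cw_ii^{-3/4}$. Finally, for $|x-x'|\le i^7$,
\begin{equation}\label{smooth}
\sum_on_o|p_o(x)-p_o(x')|+\sum_{x''}|Y_i(x-x'')-Y_i(x'-x'')|\le Cw_i/i .
\end{equation}
\end{lemma}

\begin{proof}
Write $Y_i=\sum_Qn(Q)\,p_Q\otimes p_Q$ with $n(Q)=\varpi(\langle Q\rangle)|Q|^2$. Round each $Q$ outward to the grid of spacing $\ell=\ell_*i^6\le i^7$. Give each rounded box the total strength of the boxes rounded to it.

Enlarging a box by $i^7$ on every side adds at most $Ci^{8d-1}$ sites. For a fixed shape, the change in $\sum_Qn(Q)p_Q(x)$, summed in absolute value over translates, is therefore at most $C\varpi|Q|i^{8d-1}$. This holds both for rounding and for a shift of $x$ by at most $i^7$. The sum over shapes is at most $Cw_i/i$.

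Now discard the rounded boxes of strength less than $i$. At most $C(i^8/\ell)^d$ rounded boxes have a given corner, so the discarded strength per site is at most $Ci^{1+8d}\ell^{-2d}\le Ci^{-3}\le Cw_i/i$. These estimates give~\eqref{smooth}. They also give the bound on $Y_i-\bar Y_i$, since $(Ci^8)^\gamma\le Ci^{1/4}$. The function $\sum_on_op_o$ is constant on grid cubes and is grid-periodic, hence constant.
\end{proof}

We work on a torus $\T$ of side $L=n!$, with periodized kernels. We use only indices $i$ up to a cutoff that tends to infinity slowly with $L$, so that all grids and boxes fit in $\T$.

\subsection{Bounded auxiliary fields}
Let $g(y)=\chi(y)y$, where $0\le\chi\le1$ is smooth, equals $1$ on $\K_{3\eta}$, and is supported in $\K_{4\eta}$. Thus $g$ takes values in $\K_{4\eta}$. Let
\[
U(y)=\Lambda\int_{|e|=1}\phi\big(e\cdot y-s_\K(e)-2\eta\big)\,\dd e .
\]
Here $\phi$ is smooth, $\phi=0$ on $(-\infty,0]$, $\phi''>0$ on $(0,\infty)$, and $\phi''=1$ on $[1,\infty)$. Then $U$ is convex, vanishes on $\K_{2\eta}$, and has bounded derivatives of all orders $\ge2$. Outside $\K_{3\eta}$ we have $\nabla^2U\ge c\Lambda$ and $U\ge c\Lambda(1+|y|^2)$. Fix $\Lambda$ so large that, for all $|m|\le\max|\sigma|$,
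\begin{equation}\label{Udom}
U(y)\ge m\cdot(g(y)-y),\qquad\nabla^2U\ge\nabla^2(m\cdot g).
\end{equation}
Define $v_o$ by
\begin{equation}\label{HS}
e^{n_o|m|^2/2}=e^{v_o(m)}\Big(\frac{n_o}{2\pi}\Big)^{N/2}\int e^{n_o[m\cdot g(y)-|y|^2/2-U(y)]}\,\dd y .
\end{equation}
So $e^{-v_o(m)}$ is the expectation, under the Gaussian law of mean $m$ and variance $1/n_o$, of a function with values in $[0,1]$ that equals $1$ on $\K_{2\eta}$. Restricting to the ball of radius $\eta$ around the projection of $m$ on $\K_\eta$ gives
\begin{equation}\label{vbound}
0\le v_o(m)\le\tfrac12n_o\dist(m,\K_\eta)^2+Ce^{-cn_o}.
\end{equation}
The derivatives of $v_o$ of order $k\le R$ are bounded by $Cn_o^k$. On $\K_{3\eta/2}$ they are bounded by $Ce^{-cn_o}$.

Write $\sigma_o=\sum_xp_o(x)\sigma_x$. Let $\V_i$ be the class of perturbations
\[
V=\tfrac12(\sigma,E\sigma)+\sum_{i'\ge i}\sum_{o\in\mathcal O_{i'}}\lambda_ov_o(\sigma_o),\qquad\|E\|_*\le i^{-1/2},\quad\lambda_o\in[0,1],
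\]
with $E$ symmetric. Note that $\frac r2(\sigma,Y_i\sigma)\in\V_i$ for $r\in[0,1]$. For a field $b=(b_x)$, consider the measure with weight
\[
\exp\{\tfrac12(\sigma,J_i\sigma)+V+(b,\sigma)\}\prod_x\mu_\theta(\dd S_x).
\]
Let $W_{i,V}(b)$ be its log-partition function and $m_{i,V}(b)=\nabla W_{i,V}(b)$ its magnetization profile. We omit $V$ when $V=0$. For constant $b$ we put $P_i(b)=W_i(b)/|\T|$.

Let $i<i'$ and $V\in\V_{i'}$, and set
\begin{equation}\label{Vprime}
V'=V+\sum_{i\le l<i'}\Big[\tfrac12(\sigma,(Y_l-\bar Y_l)\sigma)+\sum_{o\in\mathcal O_l}v_o(\sigma_o)\Big].
\end{equation}
Then $V'\in\V_i$, because $Cw_ll^{-3/4}\le l^{-1/2}-(l+1)^{-1/2}$. By~\eqref{HS}, the model $(i',V)$ in the field $b$ is \emph{exactly} a mixture of the models $(i,V')$ in the fields
\[
\Theta=b+\mathsf Pg(y),\qquad(\mathsf Py)_x=\sum_on_op_o(x)y_o .
\]
Here $o$ ranges over $\mathcal O_i\cup\dots\cup\mathcal O_{i'-1}$. The mixing measure has density proportional to
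\begin{equation}\label{mix}
\exp\Big\{W_{i,V'}(\Theta)-\sum_on_o\big(\tfrac12|y_o|^2+U(y_o)\big)\Big\}.
\end{equation}

Let $\Osc_if=\max_{|x-x'|\le i^7}|f_x-f_{x'}|$ and $\|f\|_i=\|f\|_\infty+i\Osc_if$. The admissible fields at scale $i$ form the convex set
\[
\D_i=\{b:\ b_x\in t_i\K_{4\eta}\text{ for all }x,\ \ \Osc_ib\le t_i/i\}.
\]
We have $t_{i+1}/(i+1)+Cw_i/i\le t_i/i$. So by~\eqref{smooth}, if $b\in\D_{i'}$ then $\Theta\in\D_i$ for every $y$. Likewise $b+\sum_{i\le l<i'}Y_lf^{(l)}\in\D_i$ whenever the $f^{(l)}$ take values in $\K_{4\eta}$. Also
\begin{equation}\label{Pnorm}
\|\mathsf Py\|_i\le C(t_i-t_{i'})\|y\|_\infty .
\end{equation}

\subsection{The initial scale}
Derivatives in $b$ are measured as multilinear maps on $\ell^\infty$. An \emph{observable} is a function $\mathsf O$ of at most two spins with $|\mathsf O|\le1$.

\begin{lemma}\label{base}
Let $V\in\V_{i_0}$, let $b$ take values in $\K_{4\eta}$, and write $m=m_{i_0,V}(b)$.
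\begin{enumerate}
\item The derivatives in $(\theta,b)$ of order at most $R$ of the expectation of any observable are bounded by $C$.
\item $|m_x-\nabla G(b_x)|\le Ci_0^{-1/2}$.
\item $\sum_{x'}|\partial m_x/\partial b_{x'}|\,|x-x'|^\gamma\le C$.
\item If $\tilde V\in\V_{i_0}$ and $V-\tilde V\in\V_i$, then $\|m-m_{i_0,\tilde V}(b)\|_\infty\le Ci^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: small terms and rare terms.}
Let $\pi_x$ be the probability measure proportional to $e^{b_x\cdot\sigma}\mu_\theta$. Call $o$ \emph{bad} if $\sigma_o$, evaluated with $\beta=\beta_0$, lies outside $\K_\eta$. This event does not depend on $\theta$. We may assume that changing $\beta_0$ to $\beta$ moves $\sigma$ by at most $\eta/4$. Write
\[
e^{\lambda_ov_o}=e^{\lambda_ov_o1_{\rm good}}(1+\varphi_o),\qquad\varphi_o=(e^{\lambda_ov_o}-1)1_{\rm bad}\ge0 .
\]
The pair terms and the terms $\lambda_ov_o1_{\rm good}$ form a family of functions $H_A$ of the spins in sets $A$. Each $H_A$, with its $\theta$-derivatives up to order $R$, is bounded by a number $\varepsilon_A$, and
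\begin{equation}\label{small}
\sum_{A\ni x}\varepsilon_A|A|^{R+1}(1+\diam A)^\gamma\le Ci_0^{-1/2}.
\end{equation}
Indeed, a site lies in at most $Ci^{8d}$ boxes of $\mathcal O_i$, and $n_o\ge i$. The terms coming from an element of $\V_i$ contribute at most $Ci^{-1/2}$ to~\eqref{small}.

Expand $\prod_o(1+\varphi_o)$ and group overlapping boxes. This gives a sum over disjoint \emph{polymers} $X$, each a connected union of cells. The polymer $X$ carries the measure $\nu_X=F_X\prod_{x\in X}\pi_x$. Here $F_X$ is the sum of $\prod\varphi_o$ over the connected families of boxes with union $X$.

\emph{Step 2: a Peierls bound.}
Let $\sigma_\Delta$ be the average over a cell $\Delta$. By~\eqref{vbound}, convexity and $\sum_on_op_o\le1$,
\[
F_X\le\prod_{Q_o\subset X}(1+\varphi_o)\le\exp\Big\{\frac12\sum_{\Delta\subset X}|\Delta|\dist(\sigma_\Delta,\K_\eta)^2+o(|X|)\Big\},
\]
where $o(\cdot)$ refers to $\alpha\downarrow0$. Moreover $F_X=0$ unless $X$ is a union of bad boxes.

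In a bad box, a fraction $c$ of the cells satisfy $\dist(\sigma_\Delta,\K)\ge\eta/2$. The maximal function over boxes is bounded on $\ell^2$, by iterating the one-dimensional maximal inequality. So a fraction $c'$ of the cells of $X$ have this property. For these cells, $\dist(\sigma_\Delta,\K_\eta)^2\le\dist(\sigma_\Delta,\K)^2-\eta^2/4$.

Next, restrict the maximum in~\eqref{dual} to a net of mesh $1/|\Delta|$ in a bounded set, and apply~\eqref{trapeq}. This gives
\[
\int e^{|\Delta|\dist(\sigma_\Delta,\K)^2/2}\prod_{x\in\Delta}\dd\pi_x\le C|\Delta|^N .
\]
Hence $\nu_X$ has mass at most $e^{-2c|X|}$. Each derivative in $(\theta,b)$ costs a factor $C|X|$. So $\nu_X$ and its derivatives up to order $R$ have total variation at most $e^{-c|X|}$. At most $C^k$ polymers with $k$ cells contain a given site, and cells are large. Thus $\sum_{X\ni x}e^{-c|X|/2}$ is smaller than any power of $\alpha$.

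\emph{Step 3: backward sampling.}
We adapt the construction of~\cite{FFG}. A state consists of a hidden spin at every site and a family of disjoint polymers, each marked with spins. The actual spin is the mark inside polymers and the hidden spin elsewhere. Give a state the weight $\prod\pi_x\prod\nu_X\exp\sum_AH_A$, with $H_A$ evaluated on the actual spins. The actual spins then have the desired law.

Shift $H_A$ so that $-2\varepsilon_A\le H_A\le0$. The following dynamics is reversible.
\begin{itemize}
\item At rate $1$, the site $x$ proposes a hidden spin drawn from $\pi_x$. It is accepted with probability $\prod_{A\ni x}e^{H_A(\rm new)}$.
\item Each polymer that is present dies at rate $1$.
\item The polymer $X$ is proposed at rate $\exp\{-c|X|+2\sum_{A\cap X\ne\emptyset}\varepsilon_A\}$. Its mark is drawn from the sub-probability measure $e^{c|X|}\nu_X$, and the proposal is discarded with the remaining probability. If $X$ meets no polymer that is present, it is accepted with probability $\prod_{A\cap X\ne\emptyset}e^{H_A({\rm new})-H_A({\rm old})-2\varepsilon_A}$.
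\end{itemize}
Each factor in these products lies in $[e^{-4\varepsilon_A},1]$. Realize it by an independent test that is \emph{called} with probability $4\varepsilon_A$. A test that is not called is passed. A called test is passed with the probability that reproduces the factor.

Assign lifetimes to all polymer proposals in advance. To find the stationary state at a site $x$ and a given time, examine the last hidden-spin proposal at $x$ and the polymer proposals covering $x$ that could still be alive. Each of these requires the earlier state only on the sets $A$ of its called tests and, for a polymer, on $X$. Iterating produces a random \emph{clan} of proposals and called tests.

The law of the clan does not depend on $(\theta,b)$. The queries are dominated by a branching process, and by~\eqref{small} and Step~2 its offspring number has $R$-th moment at most $Ci_0^{-1/2}$. So the size of the clan has a bounded $R$-th moment. Summing over generations shows that $\sum|x-x'|^\gamma$, taken over the queried sites $x'$, has bounded mean.

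Given the clan, the expectation of an observable is an integral against one probability kernel for each proposal or called test. Each kernel has bounded derivatives in total variation and depends on $b$ only at its own sites. Leibniz' rule gives (1) and (3).

With probability $1-O(i_0^{-1/2})$ the clan is a single untested proposal from $\pi_x$, which gives (2). For (4), treat the terms of $V-\tilde V$ as separate $H_A$, and use the same clan for both models. The outputs agree unless the clan contains a called test of such a term or a polymer with $|X|\ge i^6$. This has probability at most $Ci^{-1/2}$.
\end{proof}

By (2), Lemma~\ref{trap} and the mixture representation, we always have
\begin{equation}\label{inK}
m_{i,V}(b)_x\in\K_\eta\qquad\text{for }V\in\V_i,\ b\in\D_i .
\end{equation}

\subsection{From one scale to the next}
Write $D$ for the derivative in $b$. The sharp susceptibility bound at scale $i$ is the statement
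\[
({\rm H}_i)\qquad\|Dm_{i,V}(b)f\|_\infty\le3\|f\|_i/t_i\quad\text{for all }V\in\V_i,\ b\in\D_i\text{ and }f .
\]

\begin{lemma}\label{crude}
Suppose that $({\rm H}_i)$ holds for $i_0\le i<I$ and all $\theta$ in an open set. Then the following hold on that set for $V\in\V_I$ and $b\in\D_I$, with $t=t_I$.
\begin{enumerate}
\item The derivatives in $(\theta,b)$ of order at most $R$ of the expectation of any observable are bounded by $Ct^{-C}$.
\item $\|m_{I,V}(b)-m_I(b)\|_\infty\le Ct^{-C}I^{-1/2}$.
\item If $|\omega_x-\omega_{x'}|\le|x-x'|^\gamma$ for all $x,x'$, then the commutator with multiplication by $\omega$ satisfies $\|[\omega,Dm_{I,V}(b)]f\|_\infty\le Ct^{-C}I^{8\gamma}\|f\|_I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Go from $i_0$ to $I$ in $O(1+\log(1/t))$ steps $i\to i'$ with $t_{i'}\ge(1-c_0)t_i$, where $c_0$ is a small constant. Lemma~\ref{base} starts each of the recursions below.

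In one step, write $m=m_{i,V'}$ and $(\Pi f)_o=\sum_xp_o(x)f_x$. The measure~\eqref{mix} is invariant for the Langevin dynamics
\[
\dd y_o=\big[g'(y_o)^{T}(\Pi m(\Theta))_o-y_o-\nabla U(y_o)\big]\dd\tau+\sqrt{2/n_o}\,\dd B_o .
\]
The Jacobian of the drift is $-\mathsf A+g'^T\Pi\,Dm\,\mathsf Pg'$. By~\eqref{Udom}, $\mathsf A$ is block diagonal with symmetric blocks $\ge1$. By $({\rm H}_i)$ and~\eqref{Pnorm}, $Dm\,\mathsf P$ has norm at most $Cc_0$ on $\ell^\infty$. Choose $c_0$ so that the second term of the Jacobian has norm at most $1/2$. The flow then contracts in $\ell^\infty$ at rate $1/2$, and
\begin{equation}\label{duh}
\text{a source of size $q$ in the linearized equation produces a response of size at most $2q$.}
\end{equation}
Start the flow at $y=0$. An expectation at scale $i'$ is the long-time limit of the mean of the corresponding expectation at scale $i$ in the field $\Theta$. The noise does not depend on $(\theta,b)$. So it suffices to bound derivatives along each path, uniformly in time.

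(1) Let $a_i(k,l)$ be the supremum of the norms of those derivatives of $m_{i,V}$ that have $k$ \emph{smooth} directions and $l$ \emph{general} directions. Smooth directions are fields measured in $\|\cdot\|_i$. General directions are variations of $(\theta,b)$ measured in the sup norm. Order the pairs $(k,l)$ first by $k+l$ and then by $l$. By $({\rm H}_i)$, $a_i(1,0)\le3/t_i$.

For a smooth direction $f$ with $\|f\|_{i'}\le1$, \eqref{duh} gives $\|\partial_fy\|_\infty\le C/t_i$. Hence $\|\partial_f\Theta\|_i\le C$. For a general direction, $\|\partial y\|_\infty\le Ca_i(0,1)$, and the variation of $\Theta$ acquires a smooth part of norm at most $Ct_ia_i(0,1)$. Using $({\rm H}_i)$ once more gives $a_{i'}(0,1)\le Ca_i(0,1)$.

Now differentiate the equation $k+l\ge2$ times. The top derivative of $y$ solves the linearized equation. By the chain rule and the preceding paragraph, its source is at most $Ca_i(k,l)$ plus a polynomial in $1/t_i$ and in the $a_i(k',l')$ with $(k',l')$ earlier than $(k,l)$. Using~\eqref{duh} and the bound on $Dm\,\mathsf P$, we get
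\[
a_{i'}(k,l)\le Ca_i(k,l)+\text{such a polynomial}.
\]
There are only logarithmically many steps, so induction on $(k,l)$ gives $a_I(k,l)\le Ct^{-C}$. The same chain rule now gives this recursion for the expectation of any observable.

(2) Run two flows with the same noise, for two perturbations whose magnetizations at scale $i$ differ by at most $\delta$ on $\D_i$. By contraction, the paths differ by at most $C\delta$. So the magnetizations at scale $i'$ differ by at most $C\delta$. At the initial scale the two perturbations differ by $V$, and Lemma~\ref{base}(4) applies.

(3) Let $\Xi_i$ be the best constant in (3) at scale $i$. Extend $\omega$ to the variables $o$ by evaluating it at a site of $Q_o$. Then $[\omega,\Pi]$ and $[\omega,\mathsf P]$ have norm at most $CI^{8\gamma}$. Put $\mathsf Sf=\partial_fy$. The vector $[\omega,\mathsf S]f$ solves the linearized equation with source
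\[
g'^T[\omega,\Pi\,Dm]\,\partial_f\Theta+g'^T\Pi\,Dm\,[\omega,\mathsf P]g'\mathsf Sf .
\]
For $\|f\|_{i'}\le1$ this is at most $C\Xi_i+Ct^{-C}I^{8\gamma}$. The commutator at scale $i'$ is the limiting mean of
\[
[\omega,Dm]\,\partial_f\Theta+Dm\,[\omega,\mathsf P]g'\mathsf Sf+Dm\,\mathsf Pg'[\omega,\mathsf S]f .
\]
Hence $\Xi_{i'}\le C\Xi_i+Ct^{-C}I^{8\gamma}$, which gives (3).
\end{proof}

A $\theta$-derivative of $P_I$ is a combination of expectations of observables, with smooth and summable coefficients. So (1) also bounds the derivatives of $P_I$.

\begin{lemma}\label{char}
Assume the hypothesis of Lemma~\ref{crude}. Let $i_0\le k\le I$, $b\in\D_I$, $m=m_I(b)$ and $b'=b+(T_k-T_I)m$. Then $b'\in\D_k$ and
\[
\|m_k(b')-m\|_\infty\le Ct_I^{-C}/k .
\]
If $b$ is constant, then also $\big|P_I(b)-P_k(b')+\frac12(t_k-t_I)|m|^2\big|\le Ct_I^{-C}/k$.
\end{lemma}

\begin{proof}
Consider the coupling $J_i+rY_i$ with $0\le r\le1$. Lemma~\ref{crude} applies to it, as a perturbation in $\V_i$. Its log-partition function solves Polchinski's equation
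\[
\partial_rW=\tfrac12\operatorname{Tr}(Y_iD^2W)+\tfrac12(DW,Y_iDW).
\]
Starting from $b$ at scale $I$, follow the characteristics $\partial_rb=-Y_iDW$ backward to scale $k$. They stay in the admissible sets by~\eqref{inK}.

Along them, $m_x$ changes at rate $\frac12\operatorname{Tr}(Y_iD^2m_x)$. The kernel $Y_i$ is a Gram matrix with diagonal $Y_i(0)$. So by Grothendieck's inequality~\cite{Pi}, this rate is at most $CY_i(0)$ times the norm of the bilinear form $D^2m_x$ on $\ell^\infty$. Since $\sum_{i\ge k}Y_i(0)\le C/k$, the total change in $m$ is at most $Ct_I^{-C}/k$. The endpoint of the characteristic is therefore within $Ct_I^{-C}/k$ of $b'$, and Lemma~\ref{crude}(1) gives the first claim.

For constant fields, the pressure changes along the characteristics at rate $-\frac12w_i|m|^2+O(Y_i(0)\|Dm\|)$. Integration gives the second claim.
\end{proof}

\subsection{Construction of the Landau function}
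For $j\ge1$, let $i_j$ be the first index with $t_{i_j}\le2^{-j}$. Then $t_{i_j}=(1+o(1))2^{-j}$ and $8\alpha\log i_j=j\log2+O(1)$. We construct functions $\Phi_j$ with non-convexities $\kappa_j$. For a small fixed $r_0$, put
\begin{align*}
\U_j&=\{|\theta-\theta_0|<r_0(1+2^{-j}),\ \kappa_{j-1}(\theta)<2^{-j}/10\},\\
\U_j^-&=\{|\theta-\theta_0|\le r_0(1+2^{-j-1}),\ \kappa_{j-1}(\theta)\le2^{-j}/15\}.
\end{align*}

\begin{proposition}\label{ind}
There are functions $\Phi_1,\Phi_2,\dots$, defined as far as the torus permits, with these properties.
\begin{enumerate}
\item[(a)] $({\rm H}_i)$ holds on $\U_j$ for $i\le i_j$.
\item[(b)] $\|\Phi_j-\Phi_{j-1}\|_{C^{M+1}}\le C2^{Cj}i_{j-1}^{-c}$.
\item[(c)] Let $\theta\in\U_j^-$ and $t=t_{i_j}$. If $b\in t\K_{3\eta}$ is constant and $m=m_{i_j}(b)$, then
\[
P_{i_j}(b)=b\cdot m-\Phi_j(m)-\tfrac t2|m|^2,\qquad\nabla\Phi_j(m)+tm=b .
\]
\end{enumerate}
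\end{proposition}

\begin{proof}
We use induction on $j$. By (b), all $\Phi_j$ are uniformly close to $\Phi_0$, and $\U_{j+1}\subset\U_j^-$.

At stage $j$ we compare with an earlier stage $j'$. Put $j'=0$ if $j\le\log\log(1/\alpha)$, and $j'=\lfloor j/10\rfloor$ otherwise. Let $k=i_{j'}$. Call a quantity \emph{negligible} if it is at most $C2^{Cj}k^{-c}$. For every fixed $K$, a negligible quantity is at most $\alpha^{c}2^{-Kj}$ once $\alpha$ is small, uniformly in $j$. The constants in the negligible terms below come from Lemmas~\ref{base}--\ref{char} and (b), so they do not grow during the induction.

Fix $\theta\in\U_j$ and write $\Phi=\Phi_{j-1}$. We prove $({\rm H}_I)$ successively for $i_{j-1}<I\le i_j$, starting with $I=i_0$ if $j=1$. Along with it we prove, with $t=t_I$,
\begin{equation}\label{lip}
\|m_I(b)-m_I(\tilde b)\|_\infty\le\frac2t\|b-\tilde b\|_\infty+\text{negligible},\qquad b,\tilde b\in\D_I .
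\end{equation}
Lemmas~\ref{crude} and~\ref{char} are available at $I$, since they need $({\rm H}_i)$ only for $i<I$.

\emph{Step 1: a local Landau equation.}
Let $b\in\D_I$, let $m=m_I(b)$, and let $\mathsf K=\sum_{k\le i<I}(w_i-Y_i)$. We claim that
\begin{equation}\label{local}
\nabla\Phi(m_x)+tm_x+(\mathsf Km)_x=b_x+\text{negligible}.
\end{equation}
By Lemma~\ref{char}, $m=m_k(b')$ up to a negligible error, where $b'=b+(T_k-T_I)m$. If $j'=0$, the claim follows from Lemma~\ref{base}(2), because $\nabla G^*(m)=\nabla\Phi_0(m)+m$. We use (b) to replace $\Phi_0$ by $\Phi$.

Suppose that $j'>0$. Then $I\ge k^9$. By translation invariance and Lemma~\ref{crude}(1), the values of $m$ at neighboring sites differ by at most $Ct^{-C}/I$. The same is then true of $b'$. Hence
\[
|b'_{x'}-b'_{x''}|\le Ct^{-C}I^{-\gamma}|x'-x''|^\gamma .
\]
Fix $x$ and interpolate linearly between $b'$ and the constant field $b'_x$. Apply Lemma~\ref{crude}(3) at scale $k$, with $f$ constant and $\omega$ a multiple of a component of $b'-b'_x$. Since $\omega_x=0$, it shows that $m_k(b')_x$ differs from the magnetization in the constant field $b'_x$ by at most $Ct^{-C}(k^8/I)^\gamma$. This is negligible.

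Moreover $b'_x\in t\K_{4\eta}+(t_k-t)\K_\eta\subset t_k\K_{3\eta}$. So (c) at stage $j'$ gives $\nabla\Phi_{j'}(m_x)+t_km_x=b'_x$ up to a negligible error. By (b), this is~\eqref{local}.

\emph{Step 2: the Hessian along the profile.}
If $I=i_0$, then $\mathsf K=0$. Otherwise Lemma~\ref{crude}(2) at scale $I-1$ shows that $m_I-m_{I-1}$ is negligible. Apply~\eqref{lip} at $I-1$ to $b$ and a translate of $b$. This gives
\[
|m_x-m_{x'}|\le C\big(I^{-1}+|x-x'|I^{-8}\big)+o(t).
\]
Since $\sum_{i<I}w_i(i/I)^8\le C\alpha t$, we get $\mathsf Km=o(t)$ as $\alpha\downarrow0$. Now~\eqref{local} and~\eqref{inK} give $|\nabla\Phi(m_x)|\le5\rho t$. Also $\kappa_{j-1}(\theta)\le t/9$. By~\eqref{hess} and the choice of $\rho$,
\begin{equation}\label{pos}
\nabla^2\Phi\ge-t/2\quad\text{within distance $\rho t$ of every $m_x$.}
\end{equation}

\emph{Step 3: the sharp bound.}
Let $\tilde m=m_I(\tilde b)$, and suppose first that $\|m-\tilde m\|_\infty\le\rho t$. Choose $x$ maximizing $|m_x-\tilde m_x|$. The kernels $Y_i$ are nonnegative with row sums $w_i$, so
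\[
(m_x-\tilde m_x)\cdot(\mathsf K(m-\tilde m))_x\ge0 .
\]
Subtract the two equations~\eqref{local} at $x$, take the inner product with $m_x-\tilde m_x$, and use~\eqref{pos}. This gives~\eqref{lip}. The general case follows by dividing the segment from $b$ to $\tilde b$ into $Ct^{-C}$ pieces.

By Lemma~\ref{crude}(2), \eqref{lip} also holds for $m_{I,V}$. Let $\|f\|_I\le1$. For $0<\delta<1$, the fields $(1-\delta)b$ and $(1-\delta)b+c\delta tf$ both lie in $\D_I$. Compare them by~\eqref{lip} and use the bound on second derivatives. Taking for $\delta$ the square root of the error in~\eqref{lip}, we obtain $\|Dm_{I,V}(b)f\|_\infty\le2/t+\text{negligible}$. This proves $({\rm H}_I)$, and hence (a).

\emph{Step 4: the correction.}
Let $t=t_{i_j}$, and let $\Gamma_j(\theta,\cdot)$ be the Legendre transform of $P_{i_j}$. Define
\[
\A_j=\{(\theta,m_{i_j}(b)):\ \theta\in\U_j,\ b\in t\K_{4\eta}\text{ constant}\}.
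\]
Define $\A_j^-$ in the same way with $\U_j^-$ and $\K_{3\eta}$.

For constant fields $\mathsf Km=0$. So the difference argument of Step~3, applied to~\eqref{local}, gives $(\nabla^2\Phi+t)\nabla^2P_{i_j}=1+\text{negligible}$. Thus $\nabla^2P_{i_j}\ge c$. By Lemma~\ref{crude} and the inverse function theorem, $\Gamma_j$ has derivatives up to order $2M+2$ bounded by $C2^{Cj}$ on $\A_j$. For the same reason, $\A_j$ contains a $c2^{-Cj}$-neighborhood of $\A_j^-$.

Choose a smooth cutoff $\chi_j$, supported in $\A_j$ and equal to $1$ near $\A_j^-$, whose derivatives up to that order are bounded by $C2^{Cj}$. Set
\[
\Phi_j=\Phi_{j-1}+\chi_j\big(\Gamma_j-\tfrac t2|m|^2-\Phi_{j-1}\big).
\]
Then (c) holds.

To prove (b), let $t'=t_{i_{j-1}}$ and $\delta=C2^{Cj}i_{j-1}^{-1/2}$, and take $m=m_{i_j}(b)$ in $\A_j$. The field $b'=b+(t'-t)m$ lies in $t'\K_{2.6\eta}$. For $j\ge2$, Lemma~\ref{char} and the inverse function theorem give $m=m_{i_{j-1}}(b'')$ with $b''=b'+O(\delta)$. Hence $\A_j\subset\A_{j-1}^-$. The second part of Lemma~\ref{char} gives
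\[
\Gamma_j(m)=\Gamma_{j-1}(m)-\tfrac12(t'-t)|m|^2+O(\delta)=\Phi_{j-1}(m)+\tfrac t2|m|^2+O(\delta).
\]
For $j=1$, the outer equality follows in the same way from Lemma~\ref{base}(2) and $P_{i_0}=G+O(\|J_{i_0}\|_*)$.

So the compactly supported function $\Phi_j-\Phi_{j-1}$ is $O(\delta)$, and its $C^{2M+2}$ norm is at most $C2^{Cj}$. Interpolation between these two bounds proves (b).
\end{proof}

If there is a reflection, then $\K$ and all the sets above are invariant under it. We then choose $\chi_j$ invariant, so that $\Phi_j$ is invariant.

\subsection{Proof of Theorem~\ref{main}}
On each torus take the last $\Phi_j$ constructed. By (b), a subsequence converges in $C^M$ as $L\to\infty$. The limit $\Phi$ satisfies $\|\Phi-\Phi_0\|_{C^M}\le\alpha^c$. Let $\U$ be the ball of radius $r_0$ around $\theta_0$.

Fix $\theta\in\U$ and $j\ge1$ with $\kappa(\theta)\le2^{-j}/30$. Such a $j$ exists when $r_0$ and $\alpha$ are small. For large $L$ in the subsequence we have $\theta\in\U_j^-$. Write $i=i_j$ and $t=t_i$. For $y\in\K$ and $m=m_i(ty)$, property (c) reads
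\begin{equation}\label{env}
\tfrac t2|y|^2-P_i(ty)=\Phi_j(m)+\tfrac t2|m-y|^2,\qquad\nabla\Phi_j(m)=t(y-m).
\end{equation}
Let $F_L$ be the free energy of the full model on $\T$.

\emph{Upper bound.}
Since $(\sigma-y,T_i(\sigma-y))\ge0$, we have $F_L\le\frac t2|y|^2-P_i(ty)$. Take for $y$ the minimizer of $\Phi_j$ on $B$. It lies in $\K$ because $\Phi_j$ is close to $\Phi_0$.

Both $y$ and $m$ are critical points of $\Phi_j+\frac t2|\cdot-y|^2$. At any critical point within distance $O(\rho)$ of the origin, $|\nabla\Phi_j|=O(\rho t)$. By~\eqref{hess}, each such point is a nondegenerate local minimum. After minimizing over $z$, we are left with a function of $u\in[-2\rho,2\rho]$ all of whose critical points are strict local minima. It has at most one. Hence $m=y$, and $F_L\le\min_B\Phi_j$.

\emph{Lower bound.}
Suppose that $F$ is differentiable in $h$ at $\theta$, with magnetization $m_\star$. Then the average of $\sigma$ over $\T$ converges to $m_\star$ in probability. We use three facts from~\cite[Sects.~3.1 and 4.2--4.5]{BCC}.
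\begin{itemize}
\item $\Phi_0(m_\star)\le\min\Phi_0+o(1)$ as $\alpha\downarrow0$, uniformly in $\theta$. So $m_\star\in\K$.
\item $J$ is reflection positive, so the infrared bound of~\cite{FILS} holds. For $k\ne0$, the normalized Fourier modes on $\T$ satisfy $\langle|\hat\sigma(k)|^2\rangle\le N/(1-\hat J(k))$.
\item $1-\hat J(k)\ge c|k|^\alpha$, uniformly in small $\alpha$.
\end{itemize}
Jensen's inequality in the full torus measure gives
\[
P_i(tm_\star)\ge-F_L+|\T|^{-1}\Big\langle tm_\star\cdot\sum_x\sigma_x-\tfrac12(\sigma,T_i\sigma)\Big\rangle\ge-F+\tfrac t2|m_\star|^2-\mathcal E-o_L(1),
\]
where
\[
\mathcal E=\frac N2\int_{[-\pi,\pi]^d}\frac{\hat T_i(k)}{1-\hat J(k)}\frac{\dd k}{(2\pi)^d}\le Ci^{-1/2}.
\]
For the last bound, split the integral at $|k|=1/i$ and use $0\le\hat T_i\le1$ and $T_i(0)\le Ci^{-8d}$.

Apply~\eqref{env} with $y=m_\star$, and combine it with the upper bound:
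\[
\Phi_j(m)+\tfrac t2|m-m_\star|^2\le F+\mathcal E+o_L(1)\le\min_B\Phi_j+\mathcal E+o_L(1).
\]
In particular $|m-m_\star|^2\le2\mathcal E/t+o_L(1)$. Let $L\to\infty$ and use (b) to replace $\Phi_j$ by $\Phi$. Both $|F-\min_B\Phi|$ and $\Phi(m_\star)-\min_B\Phi$ are then at most $C2^{Cj}i_j^{-c}\le\alpha^c2^{-Mj}$.

If $\kappa(\theta)>0$, take $j$ as large as allowed, so that $2^{-j}\le60\kappa(\theta)$. If $\kappa(\theta)=0$, let $j\to\infty$. This proves~\eqref{mainF} and~\eqref{mainm} at all points of differentiability. These points are dense, and $F$, $\Phi$ and $\kappa$ are continuous. The general case follows from the definition of $\M$. \qed

\section{Proofs: Mean-field theories}\label{s5}

\subsection{Potts model: Positive fields}
Let $h>0$. At a minimizer, $x_1$ is the largest coordinate, since otherwise an exchange would lower $\Phi^\MF$. At most one coordinate exceeds $1/\beta$, since two would give a negative direction for the Hessian. Stationarity says that $x_ke^{-\beta x_k}$ is the same for all $k\ge2$. The function $xe^{-\beta x}$ is injective on $(0,1/\beta]$, so $x_2=\dots=x_q$.

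Along this axis, the first two derivatives of $\Phi^\MF$ in $x=x_1$ are
\[
\log\frac{(q-1)x}{1-x}-\beta\frac{qx-1}{q-1}-h,\qquad\frac1{x(1-x)}-\frac{\beta q}{q-1}.
\]
At the stated parameters the second is nonnegative, and both vanish only at $x=1/2$. So the minimizer is unique, and the fourth derivative there is positive. The transverse eigenvalue is $2(q-1)-\beta>0$. By symmetry, the axis is the valley. The field $h$ changes only the first derivative, while $\beta$ changes the second. This proves Proposition~\ref{MF}(1). \qed

\subsection{Potts model: Negative fields}
Let $q=3$, and put $v=x_2+x_3$, $w=x_2-x_3$ and $r=w/v$. Then
\[
\Phi^\MF=\mathcal A(v)+v\Big(\frac{r^2}2+\frac{r^4}{12}+\frac{r^6}{30}+\cdots\Big)-\frac\beta4w^2 .
\]
The series has derivative $\artanh r$, and
\[
\mathcal A'(v)=\log\frac v{2(1-v)}+\beta\Big(1-\frac{3v}2\Big)+h .
\]
At the stated parameters, $\mathcal A''=1/(v(1-v))-27/7>0$. Also $\mathcal A'(v_0)=0$ at $v_0=7/9=2/\beta$, and $v_0\mathcal A''(v_0)=3/2$. So $(v_0,0)$ is the only stationary point with $w=0$.

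A stationary point with $r\ne0$ would have $v=v_0\artanh(r)/r>v_0$. Since $\mathcal A''$ increases on $[v_0,1)$, it would satisfy
\[
\partial_v\Phi^\MF=\mathcal A'(v)+\tfrac12\log(1-r^2)\ge\sum_{k\ge1}\Big(\frac3{2(2k+1)}-\frac1{2k}\Big)r^{2k}>0 .
\]
This is impossible. So the minimizer is unique and $w$ is its only soft direction. The exchange of states $2$ and $3$ is a reflection.

Use as parameters $\beta$ and the solution $v$ of $\mathcal A'(v)=0$. Eliminating the stiff variable gives $f''=1/v-\beta/2$, with derivatives taken in $w$. On the curve $f''=0$,
\[
f^{(4)}=\frac2{v^3}\Big(1-\frac3{2v\mathcal A''}\Big),\qquad v\mathcal A''=\frac1{1-v}-3 .
\]
So $f^{(4)}$ has a simple zero at $v_0$. There $v_0^2\mathcal A'''=45/4$, and the coefficient of $w^6$ in $f$ is
\[
v_0^{-5}\Big(\frac5{72}+\frac1{18}-\frac1{12}+\frac1{30}\Big)=\frac3{40}\,v_0^{-5}>0 .
\]
This proves Proposition~\ref{MF}(2). \qed

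\subsection{Blume--Capel model}
Up to a constant, the single-site cumulant generating function is $\log(1-p+p\cosh b)$. At $p=1/3$ its second derivative is $(2\cosh b+1)/(\cosh b+2)^2\le1/3$, with equality only at $b=0$. So at $\beta=3$ the function $\Phi^\MF$ is strictly convex, with minimizer $0$. Expansion gives $f''=1/p-\beta$ and $f^{(4)}=(3p-1)/p^3$. At $p=1/3$ the sixth cumulant is $-2/9$, so $f^{(6)}>0$. This proves Proposition~\ref{MF}(3). \qed

\section{Proofs: Actual systems}\label{s6}

Apply Theorem~\ref{main} with $M=12$ and with $u_0$ and $\epsilon$ small. Let $f$ be the reduced function of $\Phi$. By~\eqref{mainm}, the soft coordinate of every extremal magnetization satisfies
\begin{equation}\label{near}
f(\theta,u)\le\min f(\theta,\cdot)+\kappa(\theta)^M .
\end{equation}
If $\kappa(\theta)=0$, then the magnetization also lies on the valley.

We use the following consequence of the closed graph of $\M$. Suppose that along a path of parameters the extremal magnetizations always lie in one of two disjoint closed sets, and that each set is visited. Then both are visited at the same parameter.

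\begin{proof}[Proof of Theorem~\ref{crit}]
We may assume that $f^{(4)}>0$ on $[-u_0,u_0]$. Let $u_\theta$ be the zero of $f'''$, and put $a_1=-f'(\theta,u_\theta)$ and $a_2=f''(\theta,u_\theta)$. By closeness to $f^\MF$, these are local coordinates on $\mathcal P$, and they vanish at a point near $\theta_0$. With $w=u-u_\theta$,
\[
f(\theta,u)=f(\theta,u_\theta)-a_1w+\tfrac12a_2w^2+\tfrac14a_4(\theta)w^4+O(w^5),\qquad\kappa=(-a_2)_+ .
\]
Let $a_4$ be the value of $a_4(\theta)$ at $a_1=a_2=0$.

For $a_2\ge0$, $f$ is strictly convex and~\eqref{near} is exact. So $w$ is the unique solution of $a_1=a_2w+a_4(\theta)w^3+O(w^4)$. This gives (1) and (2).

For $a_2<0$, put $w=(|a_2|/a_4)^{1/2}x$ and $a_1=\lambda|a_2|^{3/2}a_4^{-1/2}$ with $|\lambda|\le1$. After subtracting $f(\theta,u_\theta)$ and dividing by $a_2^2/a_4$, the function $f$ converges to $-\lambda x-x^2/2+x^4/4$. The error in~\eqref{near} tends to zero on this scale. So every extremal magnetization has $|x|\ge1/2$, and at $\lambda=\pm1$ it has the sign of $\lambda$. Hence both signs occur at some $\lambda$. This forces $\lambda\to0$ and $x\to\pm1$, which proves (3).
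\end{proof}

\begin{proof}[Proof of Theorem~\ref{tri}]
On $\mathcal P$ the function $f$ is even, so
\[
f(\theta,u)=f(\theta,0)+\tfrac12a_2u^2+\tfrac14a_4u^4+\tfrac16a_6(\theta)u^6+O(u^8).
\]
As before, $(a_2,a_4)$ are local coordinates. Let $a_6>0$ be the value of $a_6(\theta)$ at their origin.

Let $a_4\ge0$. Then $\kappa=(-a_2)_+$, so for $a_2\ge0$ the only extremal magnetization has $u=0$. As a function of $y=u^2$, $f$ has second derivative at least $cy$. So for $a_2<0$, \eqref{near} places $u^2$ within $C|a_2|^{M/3}$ of the minimizing value $\bar y$. This value solves $a_2+a_4\bar y+a_6(\theta)\bar y^2+O(\bar y^3)=0$, which gives (1).

Let $a_4<0$. Put $u^2=|a_4|x/a_6$ and $a_2=\lambda a_4^2/a_6$ with $\lambda\in[1/8,1/4]$. Then $\kappa=O(a_4^2)$. After subtracting $f(\theta,0)$ and dividing by $|a_4|^3/a_6^2$, the function $f$ converges to $\lambda x/2-x^2/4+x^3/6$ on $x\ge0$. The minimizer of this limit is $0$ for $\lambda>3/16$, and exceeds $3/4$ for $\lambda<3/16$. At $\lambda=3/16$ the minimizers are $0$ and $3/4$.

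Thus no extremal magnetization has $x\in(1/4,1/2)$, and both sides of this interval are visited. They are therefore visited at a common $\lambda$, which must tend to $3/16$. The reflection supplies both signs of $u$. This proves (2).

Finally, add a field $h'$ in the $u$-direction at $a_2=a_4=0$. Then $\kappa=O(h')$ and
\[
f'=a_6u^5-Ah'+O\big(|u|^7+h'|u|+h'^2\big),
\]
with $A$ close to its mean-field value $1$. Under the scaling $u=h'^{1/5}x$, the variation of $f$ is of order $h'^{6/5}$, while the error in~\eqref{near} is $O(h'^M)$. This proves (3).
\end{proof}

\begin{thebibliography}{99}
\bibitem{AF} M.~Aizenman and R.~Fern\'andez, Critical exponents for long-range interactions, \emph{Lett. Math. Phys.} \textbf{16} (1988).
\bibitem{BBD} R.~Bauerschmidt, T.~Bodineau and B.~Dagallier, Stochastic dynamics and the Polchinski equation: an introduction, \emph{Probab. Surv.} \textbf{21} (2024).
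\bibitem{BLS} R.~Bauerschmidt, M.~Lohmann and G.~Slade, Three-dimensional tricritical spins and polymers, \emph{J. Math. Phys.} \textbf{61} (2020).
\bibitem{BC} M.~Biskup and L.~Chayes, Rigorous analysis of discontinuous phase transitions via mean-field bounds, \emph{Commun. Math. Phys.} \textbf{238} (2003).
\bibitem{BCC} M.~Biskup, L.~Chayes and N.~Crawford, Mean-field driven first-order phase transitions in systems with long-range interactions, \emph{J. Stat. Phys.} \textbf{122} (2006).
\bibitem{BS} P.~M.~Bleher and Ya.~G.~Sinai, Investigation of the critical point in models of the type of Dyson's hierarchical models, \emph{Commun. Math. Phys.} \textbf{33} (1973).
\bibitem{BEG} M.~Blume, V.~J.~Emery and R.~B.~Griffiths, Ising model for the $\lambda$ transition and phase separation in He$^3$--He$^4$ mixtures, \emph{Phys. Rev. A} \textbf{4} (1971).
\bibitem{BHH} D.~Brydges, T.~Helmuth and M.~Holmes, The continuous-time lace expansion, arXiv:1905.09605.
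\bibitem{DMPS} H.~Duminil-Copin, A.~Markar, R.~Panis and G.~Slade, A random walk approach to high-dimensional critical phenomena, arXiv:2605.21438.
\bibitem{FFG} R.~Fern\'andez, P.~A.~Ferrari and N.~L.~Garcia, Loss network representation of Peierls contours, \emph{Ann. Probab.} \textbf{29} (2001).
\bibitem{FILS} J.~Fr\"ohlich, R.~Israel, E.~H.~Lieb and B.~Simon, Phase transitions and reflection positivity I, \emph{Commun. Math. Phys.} \textbf{62} (1978).
\bibitem{GM} T.~Gobron and I.~Merola, First-order phase transition in Potts models with finite-range interactions, arXiv:math-ph/0609051.
\bibitem{GKP} T.~S.~Gunaratnam, D.~Krachun and C.~Panagiotis, Existence of a tricritical point for the Blume--Capel model on $\Z^d$, \emph{Probab. Math. Phys.} \textbf{5} (2024).
\bibitem{HHS} M.~Heydenreich, R.~van der Hofstad and A.~Sakai, Mean-field behavior for long- and finite range Ising model, percolation and self-avoiding walk, arXiv:0712.0312.
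\bibitem{Hu} T.~Hutchcroft, Critical long-range percolation I: High effective dimension, preprint (2025).
\bibitem{LMP} J.~L.~Lebowitz, A.~Mazel and E.~Presutti, Liquid--vapor phase transitions for systems with finite-range interactions, \emph{J. Stat. Phys.} \textbf{94} (1999).
\bibitem{LP} J.~L.~Lebowitz and O.~Penrose, Rigorous treatment of the van der Waals--Maxwell theory of the liquid--vapor transition, \emph{J. Math. Phys.} \textbf{7} (1966).
\bibitem{NS} A.~Naddaf and T.~Spencer, On homogenization and scaling limit of some gradient perturbations of a massless free field, \emph{Commun. Math. Phys.} \textbf{183} (1997).
\bibitem{Pi} G.~Pisier, Grothendieck's theorem, past and present, \emph{Bull. Amer. Math. Soc.} \textbf{49} (2012).
\bibitem{Sl} G.~Slade, Critical exponents for long-range $O(n)$ models below the upper critical dimension, arXiv:1611.06169.
\bibitem{SF} J.~P.~Straley and M.~E.~Fisher, Three-state Potts model and anomalous tricritical points, \emph{J. Phys. A} \textbf{6} (1973).
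\end{thebibliography}
\end{document}
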